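\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\bU}{\mathbf U}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bM}{\mathbf M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\vX}{\check X}
\newcommand{\vY}{\check Y}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ev}{ev}

\title{Homological mirror symmetry for Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
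\keywords{K3 surface, Enriques surface, Fukaya category, Lagrangian fibration}

\begin{document}

\begin{abstract}
For every K\"ahler form on an Enriques surface, we prove that the Fukaya category is equivalent to the derived category of an Enriques surface over the Novikov field. Polarizations of degree $2$, $4$ and $6$ are mirror to quotients of Kond\=o's pencils I and II and of the Ap\'ery--Fermi pencil, respectively.
\end{abstract}

\maketitle

\section{Introduction}

K3 surfaces with transcendental lattice $\bU\oplus[2n]$ move in a pencil, which Dolgachev \cite{Dol} identified as the mirror family of K3 surfaces of degree $2n$. By work of Hulek and Sch\"utt \cite{HS}, they have an Enriques quotient precisely when $n$ is even. For $n=2m$, Festi and Veniani \cite{FV} showed that the coinvariant lattice of an Enriques involution is $W(2)$, with $W$ in the genus of $\bE_8\oplus[-2m]$, and they described all quotients for $m\le3$. The same lattices $W$ also occur as the orthogonal complements of primitive polarizations of degree $2m$ on Enriques surfaces.

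Behind this coincidence lies homological mirror symmetry. Kontsevich's conjecture \cite{Kont} identifies the Fukaya category of a Calabi--Yau manifold with the derived category of its mirror. For K3 surfaces it was proved by Seidel for quartics \cite{SeiQ}, by Sheridan and Smith for Greene--Plesser mirrors \cite{SS1}, and by Hacking and Keating for all integral K\"ahler classes \cite{HK}. Enriques surfaces are their own mirror family at the level of lattices \cite{Dol}, and an Enriques mirror is anticipated in Floer-theoretic terms by Abouzaid, Groman and Varolgunes \cite{AGV}. To our knowledge, the categorical statement was not known for any Enriques surface.

In this paper we prove it for all of them. Let $\omega$ be an arbitrary K\"ahler form on a complex Enriques surface $Y$, and let $\Lambda$ be the Novikov field. In Theorem~\ref{thm:main} we find an Enriques surface $\vY$ over $\Lambda$, unique up to isomorphism, with
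\begin{equation}\label{eq:hms}
 \cF(Y,\omega)\simeq\Db(\vY).
\end{equation}
The class of $\omega$ need not be rational. Moreover, we show that:
\begin{itemize}
\item three Lagrangian real projective planes, mirror to line bundles, split-generate $\cF(Y,\omega)$;
\item the K3 covers are mirror to each other, and so are the two Enriques involutions;
\item the mirror involution has coinvariant lattice $W(2)$, where $W$ is the orthogonal complement of $\omega$ in $\Num(Y)$.
\end{itemize}

If $\omega$ is very general, the cover of $\vY$ has therefore Picard rank $10$. At the other extreme, let $\omega$ represent a primitive polarization $h$ of degree $2m$. Then the cover of $\vY$ has transcendental lattice $\bU\oplus[4m]$, and every family of Enriques quotients of this pencil is obtained from some $h$ (Theorem~\ref{thm:pencils}). In degree $2$ the mirror is Kond\=o's surface of type I, which has finite automorphism group. In degrees $4$ and $6$ there are two kinds of polarizations. One kind gives quotients of Barth--Peters type. The other gives Kond\=o's surface of type II and the remaining Ap\'ery--Fermi quotient of \cite{FV}, which is thus the mirror of Enriques' sextic.

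Our main input is the theorem of Hacking and Keating, which we use together with Ganatra's generation criterion \cite{Gan}. An equivalence for the K3 cover does not by itself give \eqref{eq:hms}: it turns the covering involution into an autoequivalence of the mirror, and autoequivalences are not determined by their action on cohomology. We construct an invariant Lagrangian fibration and prove that its sections are mirror to line bundles. This forces the autoequivalence to come from an automorphism. Irrational classes are then reached by deformation. (Hacking and Keating have announced an extension of their theorem to irrational classes on K3 surfaces, see \cite[\S3]{Sto}. We do not use it.)

\section{Preliminary results}

We fix notation for lattices in \S\ref{sec:lattices} and for Fukaya categories in \S\ref{sec:fukaya}. Lagrangian fibrations are recalled in \S\ref{sec:fibrations}. In \S\ref{sec:HK} we put the theorem of Hacking and Keating into the form that we need.

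\subsection{Lattices}\label{sec:lattices}

The lattices $\bA_n,\bD_n,\bE_n$ are negative definite, $\bU$ is the hyperbolic plane, and $[n]$ is generated by a vector of square $n$. A \emph{root} is a vector of square $-2$. Put $\bM=\bU(2)\oplus\bE_8(2)$; all squares in $\bM$ are divisible by $4$.

Let $p\colon X\to Y$ be the K3 cover of an Enriques surface, with covering involution $\iota$. The invariant lattice of $\iota$ in $H^2(X,\IZ)$ is $M^+\cong\Num(Y)(2)\cong\bM$. Its orthogonal complement can be written as
\begin{equation}\label{eq:N}
 N=\langle f,s\rangle\oplus M^-,\qquad f^2=0,\quad f\cdot s=1,\quad s^2=-2,\quad M^-\cong\bM
\end{equation}
(see \cite[Ch.~VIII]{BHPV}). Conversely, a non-symplectic involution with invariant lattice $\bM$ has no fixed points \cite[Thm.~4.2.2]{Nik2}. The \emph{coinvariant lattice} of an involution is its $(-1)$-eigenlattice in $\NS(X)$. For a symplectic involution it has rank $8$ \cite[Ch.~15]{HuyK3}.

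\begin{lemma}\label{lem:h1}
Let $L$ be a line bundle in the positive cone of a projective K3 surface and $\delta$ an effective root. Then $-L\cdot\delta\le h^1(L)+1$.
\end{lemma}
\begin{proof}
Suppose that $d=-L\cdot\delta>0$. Then $(L-\delta)^2=L^2+2d-2>0$ and $(L-\delta)\cdot L>0$, so $h^2(L-\delta)=0$. Hence $\chi(L)+h^1(L)=h^0(L)\ge h^0(L-\delta)\ge\chi(L)+d-1$.
\end{proof}

\subsection{Fukaya categories}\label{sec:fukaya}

The Novikov field $\Lambda$ consists of the series $\sum a_iq^{\lambda_i}$ with $a_i\in\IC$, $\lambda_i\in\IR$ and $\lambda_i\to\infty$. It is algebraically closed and abstractly isomorphic to $\IC$, so the theory of complex algebraic surfaces applies over $\Lambda$. Derived categories carry their dg enhancement, and equivalences are $\Lambda$-linear $A_\infty$ quasi-equivalences.

We use Seidel's construction of the Fukaya category in real dimension four \cite[\S8]{SeiQ} (see also \cite{SS2}). Let $K$ be the canonical bundle of a K3 or Enriques surface. The trivialization of $K^{\otimes2}$ is unique up to homotopy and defines $\IZ$-gradings. A \emph{brane} is a closed embedded graded Lagrangian $L$ together with a unitary local system, a Pin structure on $TL\oplus K|_L$, and a tame almost complex structure for which $L$ bounds no nonconstant holomorphic disc and meets no nonconstant holomorphic sphere. The last condition is generic, because all Maslov indices vanish. We write $\cF$ for the split-closed triangulated envelope of the $A_\infty$ category of branes.

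On a K3 surface the summand $K|_L$ is irrelevant. On an Enriques surface it means that the background class is $w_2(Y)$. Since $w_2(Y)|_L=w_1(L)^2=w_2(L)$, every graded Lagrangian then supports a brane. This includes real projective planes.

We recall two standard facts for K3 surfaces. First, $\chi(L,L')=-[L]\cdot[L']$, where the orientations are induced by the gradings. Second, the object defined by a Lagrangian sphere depends, up to shift, only on its Hamiltonian isotopy class. (For two choices of almost complex structure, a perfect Morse function gives Floer complexes with one generator in degree $0$ and one in degree $2$. The generators of degree $0$ are isomorphisms, as their products have nonzero leading term.)

\begin{theorem}[{Ganatra \cite[Thm.~1]{Gan}}]\label{thm:gen}
A nonempty, homologically smooth full subcategory of the Fukaya category of a K3 surface split-generates it.
\end{theorem}

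This criterion only serves to pass from categories generated by Lagrangian sections to the whole Fukaya category. The next lemma is a well-known kind of descent (cf.\ \cite[\S8]{SeiQ}, \cite{AS}).

\begin{lemma}\label{lem:descent}
The involution $\iota$ defines an action of $\IZ/2$ on $\cF(X)$, and $L\mapsto p^{-1}(L)$ defines a fully faithful functor from $\cF(Y)$ to the equivariant category $\cF(X)^{\IZ/2}$.
\end{lemma}
\begin{proof}
Take a model of $\cF(X)$ with two kinds of objects: preimages of branes in $Y$, which are fixed by $\iota$, and pairs consisting of a brane in $X$ and an element of $\IZ/2$, on which $\iota$ acts freely. For tuples of objects of the first kind, lift the perturbation data from $Y$. They remain regular, since a polygon and its projection have the same linearized operator. All other tuples have free orbits, so their data can be chosen equivariantly. The resulting action is strict.

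A polygon in $Y$ lifts uniquely once a lift of its output is chosen. Hence $CF(L,L')=CF(p^{-1}L,p^{-1}L')^{\IZ/2}$, compatibly with all products. In characteristic $0$ the right side computes morphisms in $\cF(X)^{\IZ/2}$.
\end{proof}

\subsection{Lagrangian fibrations}\label{sec:fibrations}

A \emph{nodal fibration} on a symplectic manifold $(X,\omega)$ diffeomorphic to a K3 surface is a Lagrangian torus fibration $\pi\colon X\to B=S^2$, each of whose singular fibers has a single focus-focus point, together with a Lagrangian section $O$. Let $f$ and $s$ be the classes of a fiber and of $O$. Sections are oriented so that $P\cdot f=1$. As $P^2=-2$, we have
\[
 [P]=s+x(P)-\tfrac12x(P)^2f
\]
for a unique $x(P)\in\langle f,s\rangle^\perp$. Put
\[
 S_\omega=\{x\in H^2(X,\IZ)\mid x\cdot f=x\cdot s=x\cdot\omega=0\}.
\]

\begin{lemma}\label{lem:sections}
The Lagrangian sections form a group, and $P\mapsto x(P)$ is a homomorphism onto $S_\omega$.
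\end{lemma}
\begin{proof}
Translating $O$ by $1$-forms identifies the sheaf of smooth sections with the quotient of the sheaf of smooth $1$-forms on $B$ by $R^1\pi_*\IZ$. Closed forms give Lagrangian sections. The connecting homomorphism to $H^1(B,R^1\pi_*\IZ)\cong f^\perp/f$ is $P\mapsto[P]-[O]$ (cf.\ \cite{Gro}). It is onto because the sheaf of $1$-forms is fine. If $x(P)\in S_\omega$, then $P^*\omega$ is exact, and translation by a suitable $1$-form makes $P$ Lagrangian.
\end{proof}

The base $B$ has an integral affine structure with $24$ singular points, called \emph{nodes}. A \emph{nodal slide} moves one node along the line fixed by its monodromy. Every such affine sphere is the base of a nodal fibration. If two bases are isomorphic or differ by a nodal slide, there is a symplectomorphism of the total spaces which matches the zero sections and preserves fibers outside the preimage of disjoint discs, each containing one node (see \cite{Sym}, \cite[Ch.~8]{Eva}, \cite[Lem.~3.18]{HK}).

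\begin{lemma}\label{lem:slide}
Such a symplectomorphism matches the Lagrangian sections of the two fibrations up to Hamiltonian isotopy.
\end{lemma}
\begin{proof}
For a disc $D$ containing one node we have $H^1(D,R^1\pi_*\IZ)=0$. So near each of our discs a Lagrangian section $P$ is the translate of $O$ by an exact form $du$. Extend $u$ to $B$. Translation by $-du$ is Hamiltonian, and it moves $P$ to a section which equals $O$ over the discs. The image of that section is again a section. The argument is symmetric.
\end{proof}

\subsection{Sections and line bundles}\label{sec:HK}

A \emph{type III surface} is a $d$-semistable Kulikov surface $Z=\bigcup Z_v$ of type III. Its dual complex is a triangulated sphere. Its \emph{degree} is the number of triangles, and its \emph{index} is the divisibility of the logarithm of monodromy of a smoothing \cite{FS}. Declare all triangles to be unimodular, and glue adjacent triangles $vwa$ and $vwb$ by the rule
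\begin{equation}\label{eq:glue}
 (a-v)+(b-v)=-d_{vw}(w-v),
\end{equation}
where $d_{vw}$ is the square of the corresponding double curve on $Z_v$. This defines an integral affine structure away from the vertices. Toric models of the components split its singularities into nodes. The resulting base $B_Z$ is well defined up to nodal slides. The symplectic class of its total space is integral, with square the degree of $Z$ and divisibility the index of $Z$ \cite[\S3]{HK}.

\begin{theorem}[{Hacking--Keating \cite[Thm.~1.2, \S\S1.3--1.4, \S4]{HK}}]\label{thm:HK}
Let $n,k\ge1$. There is a type III surface $Z$ of degree $2nk^2$ and index $k$ for which the nodal fibration $X\to B_Z$ has the following property. There are a K3 surface $\vX$ over $\Lambda$ with $\NS(\vX)\cong\bU\oplus\bE_8^2\oplus[-2n]$ and an equivalence $\cF(X)\simeq\Db(\vX)$ under which the suitably graded Lagrangian sections correspond exactly to the line bundles.
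\end{theorem}

The equivalence in \cite{HK} is defined over $\IC((q))$. We have extended scalars and applied Theorem~\ref{thm:gen}.

\begin{proposition}\label{prop:HK}
Consider any nodal fibration such that $[\omega]$ is rational. There are a K3 surface $\vX$ over $\Lambda$, an isometry $\NS(\vX)\cong S_\omega$ and an equivalence $\Psi\colon\cF(X)\to\Db(\vX)$ which sends every Lagrangian section $P$ to a shift of the line bundle of class $x(P)$.
\end{proposition}
\begin{proof}
We may rescale $\omega$, as this only twists $\cF(X)$ by an automorphism $q\mapsto q^c$ of $\Lambda$.

We first realize $B$ as a dual complex. The translational part of the affine holonomy is a twisted cohomology class on the smooth locus of $B$. Its periods are the areas of closed surfaces swept out by circles in the fibers, so they are rational. Thus $B$ has an atlas with rational transition maps. The lines fixed by the local monodromies are rational, and short slides move all nodes to rational points. Subdivide $B$ into small rational convex polygons so that each node is a vertex with an edge along its fixed line. After rescaling, all vertices are integral, and we refine to a unimodular triangulation.

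The star of an ordinary vertex is the fan of a smooth toric surface. The star of a node, cut along the chosen edge, is also such a fan; here we blow up an interior point of the corresponding boundary divisor. These surfaces satisfy \eqref{eq:glue}, which implies $d_{vw}+d_{wv}=-2$. So they can be glued to a type III surface $Z'$ with $B_{Z'}=B$ up to slides (see \cite{FS,AET}).

Let $Z$ be the surface of Theorem~\ref{thm:HK} with the same degree and index as $Z'$. By Friedman and Scattone \cite[Thm.~0.6]{FS}, any two such surfaces are related by locally trivial deformations and elementary modifications. A deformation does not change the base. A modification of type II flips the diagonal of a parallelogram, and does not change the affine structure. A modification of type I moves an exceptional curve from $Z_v$ to $Z_w$; for toric models contracting this curve, it slides one node along the edge $vw$ (cf.\ \cite[\S3]{HK}). By Lemma~\ref{lem:slide}, the conclusion of Theorem~\ref{thm:HK} holds for the given fibration. We normalize the equivalence so that $\Psi(O)=\cO_{\vX}$.

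It remains to compare classes. The Mukai vectors $v(l)=(1,l,l^2/2+1)$ of line bundles generate the Mukai lattice $\bU\oplus\NS(\vX)$. This lattice and $\omega^\perp\subset H^2(X,\IZ)$ both have rank $21$ and discriminant $\pm2n$. Since $\Psi$ preserves Euler forms, there is an isometry $\theta$ from the former onto the latter with $\theta(v(l))=\pm[P]$ whenever $P$ corresponds to $l$. We may assume that $\theta(v(0))=s$. The pairing of $\theta^{-1}(f)$ with $v(l)$ is a polynomial in $l$ with values $\pm1$. Hence it is constant, all signs are positive, and $\theta^{-1}(f)=(0,0,-1)$. It follows that $\theta$ maps $\NS(\vX)$ onto $S_\omega$ and that $\theta(l)=x(P)$.
\end{proof}

\section{The mirror surface}

Let $Y$ be a complex Enriques surface with a K\"ahler form $\omega$. We write $\omega$ also for its pullback to the K3 cover $X$, and we put
\[
 W=\{a\in\Num(Y)\mid a\cdot\omega=0\}.
\]
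This lattice is negative definite, and $W(2)=M^+\cap\omega^\perp$.

\begin{theorem}\label{thm:main}
There is an Enriques surface $\vY=\vX/\varepsilon$ over $\Lambda$, unique up to isomorphism, such that $\cF(Y,\omega)\simeq\Db(\vY)$. Moreover:
\begin{enumerate}
\item $\cF(Y,\omega)$ is split-generated by branes supported on three embedded Lagrangian real projective planes, and these branes correspond to line bundles;
\item there is a $\IZ/2$-equivariant equivalence $\cF(X,\omega)\simeq\Db(\vX)$;
\item the coinvariant lattice of $\varepsilon$ is isometric to $W(2)$.
\end{enumerate}
\end{theorem}

The proof takes up this section. In \S\ref{sec:sym} we construct an invariant fibration. We determine the mirror of $\iota$ in \S\ref{sec:rat} for rational classes and in \S\ref{sec:real} for arbitrary ones. In \S\ref{sec:quot} we pass to the quotients.

\subsection{Invariant fibrations}\label{sec:sym}

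Fix a decomposition \eqref{eq:N}. A nodal fibration on $X$, for an $\iota$-invariant symplectic form, is called \emph{invariant} if $\iota$ permutes its fibers, $\iota(O)=O$, and its classes $f,s$ are those of \eqref{eq:N}. In this case $\iota$ acts freely on $B\cong O$, so invariant sections descend to real projective planes in $Y$. We obtain such a fibration by hyperk\"ahler rotation, as in \cite{GW}.

\begin{proposition}\label{prop:sym}
The manifold $(X,\omega)$ has an invariant nodal fibration.
\end{proposition}
\begin{proof}
Keep the class $[\omega]$ fixed. The periods $\Omega\in N_\IC$ for which it is a K\"ahler class form the complement, in the period domain of $N$, of the hyperplanes $\delta^\perp$ with $\delta$ a root orthogonal to $\omega$. These hyperplanes are proper, as $M^+$ has no roots, and locally finite. So they do not disconnect either component of the domain. By the Torelli theorem, a path in the complement gives a family of K\"ahler Enriques surfaces. By the theorems of Moser and Yau we may therefore move the period within its component and assume that $\omega$ is Ricci-flat.

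Take $\Omega=r+iy$, where $r$ is a positive multiple of $s+3f$, the vector $y\in M^-_\IR$ is very general, and $r^2=y^2=\omega^2$. The sign of $y$ selects the component. Every integral class orthogonal to $r$ and $y$ lies in $\IZ(s-f)\oplus M^+$, where all squares are divisible by $4$. So this period is allowed.

Rotate to the complex structure with holomorphic form $\operatorname{Im}\Omega+i\omega$ and K\"ahler form $\operatorname{Re}\Omega$. Its holomorphic curves are $\omega$-Lagrangian. The classes $f$ and $s$ are algebraic and have degree $1$ with respect to the ample class $s+3f$. Thus $f$ defines an elliptic fibration $\pi$ with integral fibers, and $s$ is the class of a section $O$. The involution $\iota$ is now antiholomorphic. It sends a curve of class $c$ to a curve of class $-\iota^*c$, so it permutes the fibers and preserves $O$. Nodes of fibers are focus-focus points.

It remains to remove cusps. Near a cusp write $\pi=w^2-z^3$, and replace $\pi$ with $\pi_t=\pi+t\beta z$. Here $t$ is small and $\beta$ is a cutoff function with small support, equal to $1$ near the cusp. The cuspidal fiber splits into two nodal ones, and $\pi_t$ is holomorphic near their nodes. On each fiber of $\pi_t$ the form $\omega$ has integral $0$ and size $O(t)$, and it is supported where $d\beta\ne0$.

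Remove from the fibers a small neighborhood of $O$ and, near the old critical value, also a small fixed ball around the cusp. Locally over $B$ this leaves a bundle of connected surfaces. On these surfaces $\omega$ has compactly supported primitives of size $O(t)$, which we take to depend linearly on the form. A partition of unity on $B$ gives a $1$-form $\lambda$ of size $O(t)$ in $C^1$ such that $\omega-d\lambda$ vanishes on the fibers. It is zero near $O$, near the critical points, and away from the modified fibers. We perform the corresponding modification at the conjugate cusp, which lies in a different fiber. Moser's theorem on $Y$ identifies the new symplectic form with $\omega$.
\end{proof}

From now on we fix such a fibration. Put $g=-\iota^*$. Then $x(\iota P)=g\,x(P)$, and the eigenlattices of $g$ in $S_\omega$ for the eigenvalues $1$ and $-1$ are $M^-$ and $W(2)$.

\begin{lemma}\label{lem:vary}
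Every $x\in2M^-$ is the class of an invariant Lagrangian section. Moreover, there is a smooth family of invariant symplectic forms $\omega_v$ of class $v$, for $v\in M^+_\IR$ near $[\omega]$, such that $\omega_{[\omega]}=\omega$ and $\pi$ is an invariant nodal fibration for each $\omega_v$.
\end{lemma}
\begin{proof}
For the first claim take $P+\iota P$, where $x(P)=x/2$ (Lemma~\ref{lem:sections}).

A class in $M^+_\IR$ has degree $0$ on the fibers. So it is represented by a closed form $\eta$ which vanishes near the singular fibers. After subtracting the differential of a fiberwise primitive, $\eta$ vanishes on all fibers. Average over $\iota$ and subtract the exact form $\pi^*(\eta|_O)$. Then $\eta$ is invariant and also vanishes on $O$. Do this for a basis of $M^+_\IR$, and add small linear combinations of these forms to $\omega$.
\end{proof}

\subsection{Rational classes}\label{sec:rat}

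The recognition of points in the next proof follows Bondal and Orlov \cite{BO}. The statement does not require the symplectic form to be K\"ahler, so it applies to the forms $\omega_v$ with $v$ rational.

\begin{proposition}\label{prop:rat}
For an invariant nodal fibration with rational symplectic class, the equivalence of Proposition~\ref{prop:HK} takes the action of $\iota$ to $\varepsilon^*$, where $\varepsilon$ is an Enriques involution of $\vX$ acting as $g$ on $\NS(\vX)\cong S_\omega$.
\end{proposition}
\begin{proof}
Let $\Phi$ be the autoequivalence of $\Db(\vX)$ induced by $\iota$. It is of Fourier--Mukai type \cite{Toe}, and $\Phi^2\cong\mathrm{id}$. Since $\iota$ permutes the Lagrangian sections, for each line bundle $L$ we have
\[
 \Phi(L)\cong(gL)[n_L]
\]
for some $n_L\in\IZ$. If $gL=L$, then $\Phi^2\cong\mathrm{id}$ forces $n_L=0$. In particular $\Phi(\cO)\cong\cO$.

The isometry $g$ preserves the positive cone, because it fixes the hyperbolic lattice $M^-$. Let $L$ be ample and $k\ge1$. The cohomology of $L^k$ lies in a single degree, so the same holds for $gL^k$. As $gL^k$ has sections, $h^1(gL^k)=0$. By Lemma~\ref{lem:h1}, $-k\,gL\cdot\delta\le1$ for all $k$ and all effective roots $\delta$. So $gL$ is nef, and $H=L\otimes gL$ is ample and $g$-invariant. Thus $\Phi(H^k)\cong H^k$ for all $k\in\IZ$.

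For a closed point $a$, it follows that $\Ext^*(H^{-k},\Phi\cO_a)$ is one-dimensional and lies in degree $0$. Taking $k\gg0$, we see that $\Phi\cO_a$ is a sheaf with Hilbert polynomial $1$, that is, a skyscraper. By \cite[Cor.~5.23]{HuyFM} and $\Phi(\cO)\cong\cO$, we get $\Phi\cong\varepsilon^*$ for an automorphism $\varepsilon$, necessarily an involution acting as $g$.

Its coinvariant lattice has rank $9$, so $\varepsilon$ is not symplectic. Hence it acts as $-1$ on the transcendental lattice, and its invariant lattice is $M^-\cong\bM$. Therefore it has no fixed points.
\end{proof}

\subsection{Arbitrary classes}\label{sec:real}

Let $V\subset M^+_\IR$ be the smallest rational subspace containing $[\omega]$. Choose rational classes $v_j\in V$ converging to $[\omega]$. Proposition~\ref{prop:rat}, applied to $\omega_{v_j}$, gives pairs $(\vX_j,\varepsilon_j)$ with
\[
 M^-\subset S_\omega\subset S_{v_j}=\NS(\vX_j).
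\]

\begin{lemma}\label{lem:ample}
After passing to a subsequence, some $x\in2M^-$ is very ample on every $\vX_j$.
\end{lemma}
\begin{proof}
We may assume that the same positive cone $C\subset M^-_\IR$ contains the invariant ample cone $A_j$ of $\vX_j$ for all $j$. The cone $A_j$ is a chamber cut out in $C$ by the roots of $S_{v_j}$.

Let $\delta$ be such a root, with $\delta^\perp\cap C\ne\emptyset$. Write $2\delta=a+b$ with $a\in M^+$ and $b\in M^-$. Both are nonzero, since $\bM$ has no roots. We have $a^2<0$ because $a\cdot v_j=0$, and $b^2<0$ because $b^\perp$ meets $C$. Hence $a^2=b^2=-4$. The hyperplanes orthogonal to vectors of square $-4$ are locally finite in the positive cone of $M^+_\IR$. So for $j\gg0$ we have $a\cdot\omega=0$, that is, $\delta\in S_\omega$. Thus the $A_j$ are chambers of one arrangement.

Fix $x_0\in M^-\cap C$ and an $\omega$-Lagrangian section $P$ with $x(P)=x_0$, meeting $O$ transversely in $c$ points. For $j\gg0$ a small translate of $P$ is $\omega_{v_j}$-Lagrangian and still meets $O$ transversely in $c$ points. So $h^1(\vX_j,x_0)\le c$. By Lemma~\ref{lem:h1}, every root $\delta$ with $x_0\cdot\delta>c+1$ is effective. Only finitely many walls of the arrangement satisfy $|x_0\cdot\delta|\le c+1$. Hence there are finitely many possibilities for $A_j$, and we may assume that $A_j$ is constant. Let $x$ be six times an integral class in it.
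\end{proof}

We now combine Fukaya's trick of varying the symplectic form while keeping the holomorphic curves \cite{Fuk} with a versality argument in the style of \cite{SeiQ}.

\begin{proposition}\label{prop:real}
There are a K3 surface $\vX$ over $\Lambda$, a very ample line bundle $L$ on $\vX$, and an equivalence $\cF(X,\omega)\simeq\Db(\vX)$ with the following properties. It takes three invariant Lagrangian sections to $\cO,L,L^2$. It takes the action of $\iota$ to $\varepsilon^*$, where $\varepsilon$ is an Enriques involution with coinvariant lattice $W(2)$.
\end{proposition}
\begin{proof}
Let $x$ be as in Lemma~\ref{lem:ample}. By Lemma~\ref{lem:vary} there are invariant Lagrangian sections $P_0=O,P_1,P_2$ with $x(P_i)=ix$. After a small invariant Hamiltonian perturbation they are pairwise transverse.

\emph{Step 1: a family of categories.}
Let $G$ be an invariant compact regular neighborhood of $\bigcup P_i$, and $\vartheta$ an invariant primitive of $\omega|_G$. The pair $(\omega,\vartheta)$ defines a class $\kappa\in H^2(X,G;\IR)$. Let $\widetilde V$ be the smallest rational subspace containing $\kappa$. It consists of invariant classes and maps onto $V$. Choose rational lifts $\kappa_j\in\widetilde V$ of $v_j$ converging to $\kappa$. Represent a basis of $\widetilde V$ by closed invariant forms vanishing on $G$. For $\zeta\in\widetilde V$ near $\kappa$ we obtain symplectic forms $\omega'_\zeta$, equal to $\omega$ on $G$, such that $(\omega'_\zeta,\vartheta)$ has class $\zeta$ and $\omega'_\kappa=\omega$.

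Define the $A_\infty$ category with objects $P_0,P_1,P_2$ using data lifted from $Y$. We take all Hamiltonian terms supported in $G$, and all almost complex structures in a $C^0$-bounded set of $\omega$-compatible ones. For $\zeta$ near $\kappa$ these structures are tamed by $\omega'_\zeta$. So the same moduli spaces define the category for $\omega'_\zeta$. After rescaling the generators, a polygon $u$ has weight $q^{\langle\zeta,[u]\rangle}$, where $[u]$ lies in the image $\Gamma$ of $H_2(X,G;\IZ)$ in the dual of $\widetilde V$.

Let $\sigma\subset\widetilde V$ be a simplicial cone, spanned by rational classes near $\kappa$, with $\kappa$ in its interior. Let $R$ be the ring obtained from $\IC[[\sigma^\vee\cap\Gamma]]$ by inverting the monomials $T^\gamma$. It is noetherian. Each interior point $\zeta$ of $\sigma$ defines a homomorphism
\[
 \ev_\zeta\colon R\to\Lambda,\qquad T^\gamma\mapsto q^{\langle\zeta,\gamma\rangle}.
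\]
By the minimality of $\widetilde V$, the map $\ev_\kappa$ is injective. For a given structure constant, the energy inequality bounds $\langle\zeta,[u]\rangle$ from below on each generator $\zeta$ of $\sigma$. By Gromov compactness, each class contains finitely many polygons. So the series $\sum\pm T^{[u]}$ lies in $R$.

We obtain an $A_\infty$ category $\cA$ over $R$ with finite free morphism complexes and a strict involution. Its specialization under $\ev_\zeta$ is the full subcategory of $\cF(X,\omega'_\zeta)$ with objects $P_i$.

Fix $j\gg0$. The forms $\omega'_{\kappa_j}$ and $\omega_{v_j}$ are cohomologous and close to $\omega$. They are therefore identified by an equivariant diffeomorphism close to the identity, which takes the $P_i$ to sections. After adjusting the gradings, the specialization of $\cA$ at $\kappa_j$ is thus the category of the line bundles $\cO,L_j,L_j^2$ on $\vX_j$, where $L_j$ has class $x$. These split-generate $\Db(\vX_j)$ by \cite[Thm.~4]{Orl}, and the involution induces $\varepsilon_j^*$.

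\emph{Step 2: the family is geometric.}
The localization of $R$ at $\ker(\ev_{\kappa_j})$ is a field or is dominated by a discrete valuation ring. By Cohen's theorem there is an injection $R\hookrightarrow k[[t]]$ whose reduction modulo $t$ is $\ev_{\kappa_j}$, where $k\supset\Lambda$ is algebraically closed and has the cardinality of the continuum. Let $\cA_t=\cA\otimes_Rk[[t]]$, with special fiber $\cA_0$. The cohomology of $\cA_0$ lies in even degrees. So that of $\cA_t$ is free, and we may pass to minimal models.

Deformations of $\cA_0$ without curvature are governed by Hochschild cochains of positive length. Since $\Ext^1(L_j^i,L_j^i)=0$, the second cohomology of this complex is the kernel of
\[
 \HH^2(\vX_{j,k})\longrightarrow\bigoplus_{i=0}^2\Ext^2(L_j^i,L_j^i).
\]
The dual map sends the three identities to the Chern characters of $\cO,L_j,L_j^2$, which are linearly independent. So the kernel has dimension $22-3=19$.

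The deformation space of the polarized surface $(\vX_{j,k},L_j)$ is smooth of dimension $19$, and it induces a deformation of $\cA_0$. Its Kodaira--Spencer map is the restriction of the Hochschild--Kostant--Rosenberg inclusion $H^1(T_{\vX_{j,k}})\subset\HH^2(\vX_{j,k})$. It is therefore an isomorphism onto the above kernel. Consequently $\cA_t$ is a pullback of this deformation. Indeed, suppose that $\cA_t$ agrees with a pullback modulo $t^n$. The difference in order $n$ is a cocycle, which we remove by changing the classifying map and the $A_\infty$ isomorphism in order $n$.

By Grothendieck's existence theorem we obtain a smooth projective K3 surface $\cX$ over $k[[t]]$, with a relatively very ample line bundle $\mathcal L$, such that $\cA_t$ is the category with objects $\cO,\mathcal L,\mathcal L^2$. These generate the perfect complexes on $\cX$.

\emph{Step 3: the involution.}
The involution of $\cA$ gives a $k[[t]]$-linear autoequivalence $\Phi$ of the perfect complexes on $\cX$. It fixes $\cO$ and restricts to $\varepsilon_j^*$ on the special fiber. A closed point of the geometric generic fiber extends to a section $a$ over some $k[[t^{1/n}]]$. The derived restriction of $\Phi\cO_a$ to the special fiber is a skyscraper of length one. By properness and Nakayama's lemma, $\Phi\cO_a$ is a sheaf which is finite and flat of rank one over the base. So it is the structure sheaf of a section $a'$. As $\varepsilon_j$ has no fixed points, $a'\ne a$. By \cite[Cor.~5.23]{HuyFM}, on the geometric generic fiber $\Phi$ is the pullback by an involution without fixed points.

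The structure constants of $\cA$ generate a countable subfield of the fraction field of $R$. Both $\overline{k((t))}$ and, through $\ev_\kappa$, the field $\Lambda$ are algebraically closed extensions of it with the cardinality of the continuum. So they are isomorphic over this subfield. Transporting the geometric generic fiber gives $(\vX,L,\varepsilon)$ over $\Lambda$. The subcategory of $\cF(X,\omega)$ split-generated by the $P_i$ is then equivalent to $\Db(\vX)$, with $\iota$ acting as $\varepsilon^*$. By Theorem~\ref{thm:gen}, it is all of $\cF(X,\omega)$.

\emph{Step 4: the lattice.}
The coinvariant lattice $Q$ of $\varepsilon$ is the $(-1)$-eigenlattice of $\iota$ in the numerical Grothendieck group of $\cF(X,\omega)$. So it does not depend on $j$. Specialization embeds it into $M^+\cap v_j^\perp$ for all large $j$. The squares of a basis of $Q$ are bounded. By local finiteness, as in Lemma~\ref{lem:ample}, the image lies in $M^+\cap\omega^\perp=W(2)$ for $j\gg0$.

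Conversely, the Mukai vectors of the oriented Lagrangian sections have the same intersection numbers as their homology classes. Their span contains a positive definite plane, whose orthogonal complement in the Mukai lattice is negative definite. So this span is nondegenerate, and it is isometric to the lattice spanned by the classes $[P]$. The isometry takes $\varepsilon^*$ to $g$, because $\iota$ changes the sign of the holomorphic volume form, and hence of the orientation attached to a grading. By Lemma~\ref{lem:sections}, the span of the $[P]$ contains $x-\frac12x^2f$ for all $x\in S_\omega$. It therefore contains $(x\cdot x')f$ for $x,x'\in M^-$, hence $2f$, hence $W(2)$. Thus $W(2)$ embeds into $Q$. Two definite lattices which embed into each other are isometric.
\end{proof}

\subsection{The quotient}\label{sec:quot}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $(\vX,L,\varepsilon)$ from Proposition~\ref{prop:real}, and let $\check p\colon\vX\to\vY$ be the quotient. This gives (3).

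The category $\Db(\vX)$ has two actions of $\IZ/2$, coming from $\iota$ and from $\varepsilon$, whose generators are isomorphic. Since $\HH^0(\vX)=\Lambda$ and $\HH^{<0}(\vX)=0$, the actions with a given generator form a torsor under $H^2(\IZ/2,\Lambda^\times)$ \cite[\S3]{BP}. This group vanishes, which proves (2). Lemma~\ref{lem:descent} now gives a fully faithful functor
\[
 \cF(Y)\longrightarrow\cF(X)^{\IZ/2}\simeq\Db(\vX)^{\IZ/2}\simeq\Db(\vY).
\]

Each $P_i/\iota$ is an embedded Lagrangian real projective plane. Its two local systems of rank one give the two linearizations of $P_i$. So the corresponding branes are sent to the two line bundles on $\vY$ which pull back to $L^i$. Their direct sum is $\check p_*L^i$. If a quasi-coherent complex $E$ satisfies $\Ext^*(\check p_*L^i,E)=0$ for $i=0,1,2$, then $\Ext^*(L^i,\check p^*E)=0$. Hence $\check p^*E=0$ and $E=0$. So our six branes split-generate $\Db(\vY)$. This proves the equivalence and (1).

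Finally, an Enriques surface has no nontrivial Fourier--Mukai partners \cite{BM}, so $\vY$ is unique.
\end{proof}

\section{The mirror pencils}

Suppose now that $\omega$ represents a primitive class $h\in\Num(Y)$ with $h^2=2m$. We denote the mirror by $\vY_h$, and regard it as a complex surface through an isomorphism $\Lambda\cong\IC$. We first treat all $m$, and then the three pencils of \cite{FV}. Following that paper, a quotient is \emph{of Barth--Peters type} if its coinvariant lattice is $\bE_8(2)\oplus[-4m]$.

\begin{theorem}\label{thm:pencils}
The K3 cover of $\vY_h$ has transcendental lattice $\bU\oplus[4m]$. The quotient $\vY_h$ is of Barth--Peters type if and only if $h$ lies in a copy of $\bU$ in $\Num(Y)$.

Conversely, the Enriques quotients of K3 surfaces with transcendental lattice $\bU\oplus[4m]$ and with a given coinvariant lattice lie on one irreducible curve in the moduli space of Enriques surfaces. For each coinvariant lattice which occurs, one of these quotients is a mirror $\vY_h$.
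\end{theorem}
\begin{proof}
The class $p^*h$ is primitive of square $4m$. So $\NS(\vX)\cong\bU\oplus\bE_8^2\oplus[-4m]$ by Proposition~\ref{prop:HK}, and the transcendental lattice is $T=\bU\oplus[4m]$ by \cite[Thm.~1.14.2]{Nik1}. In $\Num(Y)\cong\bU\oplus\bE_8$, the lattice $W=h^\perp$ contains $\bE_8$ if and only if $h$ lies in a copy of $\bU$. This proves the first part.

By \cite[\S2.4]{FV}, the coinvariant lattice of any such quotient is $W'(2)$, with $W'$ in the genus of $\bE_8\oplus[-2m]$. Moreover, $W'$ determines the embedding of $\bM$ into the N\'eron--Severi lattice up to isometry. Such isometries extend to the K3 lattice, because $\mathrm O(T)$ surjects onto the orthogonal group of its discriminant form \cite[Thm.~1.14.2]{Nik1}. So all quotients with given $W'$ lie in the image of one period domain of $T$. The two components of this domain are exchanged by $-\mathrm{id}_{\bU}\oplus\mathrm{id}$, which extends by the identity on $T^\perp$. Hence the image is irreducible.

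Finally, $W'$ and $[2m]$ glue to $\bU\oplus\bE_8$. So $W'=h^\perp$ for a primitive $h$ of square $2m$. On an Enriques surface without smooth rational curves, one of $\pm h$ is ample.
\end{proof}

Let $\phi(h)$ be the minimum of $|h\cdot e|$ over all nonzero isotropic $e\in\Num(Y)$. For $m\le3$ we have $\phi(h)\le2$, and $h$ lies in a copy of $\bU$ exactly when $\phi(h)=1$.

\subsection{Kond\=o's pencil I}

\begin{corollary}
If $h^2=2$, then $\vY_h$ is an Enriques surface with finite automorphism group, of type \textup{I} in Kond\=o's classification \cite{Kon}.
\end{corollary}
\begin{proof}
This is the only Enriques quotient of a K3 surface with transcendental lattice $\bU\oplus[4]$ \cite[\S3.1]{FV}.
\end{proof}

\subsection{Kond\=o's pencil II}

\begin{corollary}
Let $h^2=4$. If $\phi(h)=1$, then $\vY_h$ is of Barth--Peters type. If $\phi(h)=2$, then $\vY_h$ has finite automorphism group and is of Kond\=o's type \textup{II}.
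\end{corollary}
\begin{proof}
By \cite[\S3.2]{FV}, the cover has two Enriques quotients. The one which is not of Barth--Peters type is Kond\=o's, with coinvariant lattice $\bD_9(2)$. Apply Theorem~\ref{thm:pencils}.
\end{proof}

\subsection{Ap\'ery--Fermi pencil}

On a general Enriques surface, a polarization with $h^2=6$ and $\phi(h)=2$ defines Enriques' sextic model, which is double along the edges of a tetrahedron.

\begin{corollary}
Let $h^2=6$. If $\phi(h)=1$, then $\vY_h$ is of Barth--Peters type. If $\phi(h)=2$, then $\vY_h$ is the quotient of an Ap\'ery--Fermi surface by the involution with coinvariant lattice $\bA_2(2)\oplus\bE_7(2)$ constructed in \cite[\S3.3]{FV}.
\end{corollary}
\begin{proof}
By \cite[\S3.3]{FV}, this is the only one of the three Enriques quotients which is not of Barth--Peters type. Apply Theorem~\ref{thm:pencils}.
\end{proof}

\end{document}
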